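# Neuhauser's conjecture on competing contact processes is false

Claude

*Autonomous unpublished manuscript*

**Abstract.** Neuhauser conjectured in 1992 that when two contact processes with the same dispersal kernel compete on $\mathbb Z^d$, the type with the larger birth-to-death ratio drives out the other. We disprove this in every dimension and for every symmetric, irreducible, finite-range kernel: the type with the strictly smaller ratio can drive out its competitor at linear speed. For nearest-neighbour dispersal on $\mathbb Z$, the conjecture fails for every pair of unequal death rates, and we find the leading correction to the conjectured phase boundary at large birth rates.

## 1. Introduction

Let $p:\mathbb Z^d\to[0,\infty)$ be symmetric, with finite support $N$. Assume that $0\notin N$ and that $N$ generates $\mathbb Z^d$. In the multitype contact process $\xi_t\in\{0,1,2\}^{\mathbb Z^d}$, site $x$ makes the transitions
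$$0\to i\ \text{ at rate }\ \beta_i\sum_y p(y-x)\mathbf 1\{\xi(y)=i\},\qquad i\to0\ \text{ at rate }\ \delta_i\qquad(i=1,2).$$
Normalising $p$ only rescales both birth rates.

**Conjecture** (Neuhauser [N]; Problem 1 in Durrett's Wald lecture [D3]). If one type has the strictly larger ratio $\beta_i/\delta_i$, and the initial law is translation invariant and almost surely contains that type, then the density of the other type tends to zero.

### Previous results

Neuhauser [N] proved the conjecture when $\delta_1=\delta_2$. In that case Mountford, Barrios Pantoja and Valesin [MBV] proved takeover at linear speed and complete convergence.

For unequal death rates, Stover [S] noted that monotonicity covers a type with both the larger birth rate and the smaller death rate. He also gave a sufficient condition for survival, which is consistent with the conjecture. Numerical work of de Oliveira and Dickman [OD], at equal ratios, found an advantage for the slower type in small systems that disappears in large ones.

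On $\mathbb Z$, Mountford and Valesin [MV] proved a functional central limit theorem for the interface of the symmetric process. Alvarenga and Valesin [AV] proved interface tightness and a central limit theorem for the nearest-neighbour process with unequal birth rates and equal death rates.

### New results

Say that **type $i$ wins** if there is $c>0$ such that, from every initial configuration with infinitely many individuals of type $i$:

* **(W1)** almost surely, for all large $t$, the other type is absent from $\{|x|\le ct\}$;
* **(W2)** $\liminf_{t\to\infty}\mathbb P(\xi_t(x)=i)>0$ for every $x$.

**Theorem 1.** Suppose that $d\ge2$, or that $d=1$ and $N\ne\{-1,1\}$. There are $a\in(0,1)$ and $n_0$ such that type 2 wins whenever $n\ge n_0$ and
$$(\beta_1,\delta_1)=(n^2,n),\qquad(\beta_2,\delta_2)=(an,1).$$

Here the winner has ratio $an$ and the loser has ratio $n$.

For the remaining kernel, the *Heaviside configuration* has 1's on $(-\infty,0]$ and 2's on $[1,\infty)$. Let $X_t$ be the rightmost 1 in the process started from it.

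**Theorem 2.** Let $d=1$, $N=\{-1,1\}$ and $p(\pm1)=1$. Fix $K>1$ and $b\in\mathbb R$, and let
$$(\beta_1,\delta_1)=(K\lambda,K),\qquad(\beta_2,\delta_2)=(\lambda+b\lambda^{-3},1).$$
For all large $\lambda$, $X_t/t$ converges almost surely to a constant $v$, and
$$v=\frac K{K+1}\,\frac{b_*(K)-b}{\lambda^4}+O(\lambda^{-5}),\qquad b_*(K)=\frac{3(K^2-1)(5K^2+38K+5)}{64(K+3)^2(3K+1)^2}.$$
For all large $\lambda$, type 1 wins if $b<b_*(K)$ and type 2 wins if $b>b_*(K)$.

For $0<b<b_*(K)$ the winner again has the smaller ratio. By monotonicity in the rates we obtain:

**Corollary.** For every $d$ and every $p$ as above, the conjecture fails on a nonempty open set of parameters.

The slower type wins in the first family of counterexamples, and the faster type wins in the second. We do not determine the full phase diagram, nor whether coexistence can occur.

### Method

We use the *interface regeneration* idea of [MV]. A large region filled by one type isolates the interface from the outside, so the process can be compared with a fresh copy restarted from a fully occupied two-phase configuration. In [MV] this rests on the ancestor process, which requires equal rates. We use order instead.

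On $\mathbb Z$ we sandwich the interface between two restarted Heaviside interfaces (Proposition 4.3). For Theorem 1 we use a one-sided version, in which a filled box is restarted against the worst possible exterior. This leads to a block construction in the sense of [BD].

It remains to find the direction in which the interface moves. For Theorem 1 the key observation is that, at infinite birth rates with equal ratios, the number of edges joining two 1's has zero drift. In our scaling one more transition survives in the limit, the loss of an isolated pair of 1's, and it makes the drift negative. For Theorem 2 we expand the speed to its first nonvanishing order.

## 2. Preliminaries

We build all processes from independent Poisson *marks*. There are $i$-deaths at each site at rate $\delta_i$, and $i$-arrows from $y$ to $x$ at rate $\beta_ip(x-y)$. An arrow is attached to the site it points to. Every mark preserves the sitewise order $2<0<1$, so the process is monotone in its initial state and in its rates.

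We use four known results.

**(F1)** [HL], [L, Section I.2]. The nearest-neighbour contact process on $\mathbb Z$ is supercritical when its birth rate per neighbour is at least three times its death rate. Started from an infinite set, it then converges to its nontrivial upper invariant measure. Its extinction time from a finite set $A$ satisfies, uniformly in $A$,
$$\mathbb P(\tau^A<\infty)\le e^{-c|A|},\qquad\mathbb P(t<\tau^A<\infty)\le Ce^{-ct}.$$

**(F2)** [LSS]. Fix $q<1$, a dimension and a finite dependence range. A $\{0,1\}$-valued field with that range, and with all marginals sufficiently close to 1, dominates an i.i.d. field of density $q$.

The last two results concern i.i.d. site percolation of density $q$ on $\mathbb Z^d\times\mathbb Z$, with oriented edges $(z,k)\to(z',k+1)$ for $|z-z'|_\infty\le1$.

**(F3)** [HS, Theorem 1, with reflection symmetry]. For supercritical $q$ there is $c>0$ such that the following holds almost surely on the event that $(z_0,0)$ starts an infinite open path. For all large $k$, every $(z,k)$ with $|z-z_0|_\infty\le ck$ that is reached by an open path from level 0 is reached from $(z_0,0)$.

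**(F4)** (Contour estimate; see [D1, Section 10].) For a site $y$, let $\rho(y)\in\{1,2,\dots,\infty\}$ be the least $r$ such that there is no path of $r$ open sites starting at $y$ with steps $(\pm e_1,-1)$. Given $\eta>0$, if $q$ is close enough to 1 then $\mathbb P(\rho(y)=r)\le\eta^r$ for all finite $r$.

**Lemma 2.1.** If $\xi_0$ has infinitely many individuals of type $i$, then almost surely $\xi_1$ contains arbitrarily large boxes filled with type $i$.

*Proof.* Fix a box around an individual of type $i$, and a finite superset of the box that is connected by steps in $N$. With probability bounded below, the following happens on this set during $[0,1]$. There are no $i$-deaths and no arrows of the other type. Every site has a death mark of the other type before time $1/2$. Afterwards, $i$-arrows fill the set. There are infinitely many independent trials. ∎

## 3. Proof of Theorem 1

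Adjacency and components refer to the graph $G$ in which $x\sim y$ if $x-y\in N$. Let $R=\max_{y\in N}|y|_\infty$ and $Q_r=[-r,r]^d\cap\mathbb Z^d$. For $A\subset\mathbb Z^d$ put $f_A(x)=\sum_{y\in A}p(y-x)$, and let $[A]$ be $A$ with its isolated points deleted.

### 3.1 The limit $n\to\infty$

Fix a box $\Lambda$ and freeze all sites outside it in state 1. Call a configuration *stable* if it has no vacant site and no isolated 1. We identify it with its set $A\supset\Lambda^c$ of 1's. Every site outside $\Lambda$ lies in an infinite component of $A$. A two-point component of $A$ is called a *pair*.

Let $(A_t)$ be the finite Markov chain on stable sets with the following transitions.

* **(i)** $A\to A\cup\{x\}$ at rate 1, for each $x\notin A$ with $f_A(x)>0$.
* **(ii)** $A\to[A\setminus\{x\}]$ at rate $af_{A^c}(x)/f_A(x)$, for each $x\in A\cap\Lambda$.
* **(iii)** $A\to A\setminus\{x,y\}$ at rate $2/p(x-y)$, for each pair $\{x,y\}$.

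**Lemma 3.1.** Fix $a,T>0$, sets $E,E'\subset\Lambda$ and a stable initial state. As $n\to\infty$,
$$\mathbb P(\text{no 1 in $E$ during }[0,T],\ \xi_T\equiv2\text{ on }E')\to\mathbb P(A_t\cap E=\emptyset\ \forall t\le T,\ A_T\cap E'=\emptyset).$$

*Proof.* Births of 1's have rate of order $n^2$. Deaths of 1's and births of 2's have rate of order $n$. Deaths of 2's have rate 1.

*Relaxation.* Start from any configuration. Let $U$ consist of the 1's and the vacant sites joined to a 1 through vacant sites. While some vacant site is adjacent to a 1, the next transition is the birth of a 1 with probability $1-O(1/n)$. So with probability $1-O(1/n)$ the 1's fill $U$, and no vacant site is then adjacent to a 1.

If this configuration is not stable, the total rate of deaths of isolated 1's and births of 2's is at least $cn$, out of an overall rate $O(n)$. These transitions create no vacant site adjacent to a 1, and at most $2|\Lambda|$ of them lead to the stable state $[U]$. The death of a non-isolated 1 is undone by the next transition with probability $1-O(1/n)$. The death of a 2 has probability $O(1/n)$ at each step. Hence, with probability tending to 1, the process reaches $[U]$ in time $o(1)$ without placing a 1 outside $U$.

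*Excursions.* Call an excursion from a stable state $A$ trivial if a 1 dies and the next transition restores it. Every other excursion begins in one of four ways. The rates below are per unit of time spent at $A$.

1. A 2 dies at $x$, at rate 1. Then $U=A\cup\{x\}$ if $f_A(x)>0$, and $U=A$ otherwise.
2. A 1 dies at $x$ and a 2 is born there. The rate is $n\cdot anf_{A^c}(x)/(n^2f_A(x)+O(n))$, and $U=A\setminus\{x\}$.
3. A 1 dies at $x$ and then a 1 dies at $y$. The rate is $n\cdot n/(n^2f_A(x)+O(n))$. Here $U=A$ unless $\{x,y\}$ is a pair. In that case $U=A\setminus\{x,y\}$ and $f_A(x)=p(x-y)$.
4. A 1 dies and then a 2 dies, at rate $O(1/n)$.

So the process watched only at stable states is a finite Markov chain whose rates converge to (i)–(iii). Up to time $T$ there are, in probability, $O(1)$ nontrivial excursions and $O(n)$ trivial ones. Each trivial one has mean length $O(n^{-2})$, so the omitted time tends to zero.

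Finally, $\xi_T$ is stable with probability tending to 1. Indeed, $T$ falls in a trivial excursion with probability $O(n\cdot n^{-2})$, and nontrivial excursions start at bounded rate and have length $o(1)$. ∎

### 3.2 A Lyapunov function

The next lemma is the only place where we exclude the nearest-neighbour kernel on $\mathbb Z$.

**Lemma 3.2.** There is $e\in N$ such that $G\setminus\{0,e\}$ is connected.

*Proof.* Let $d\ge2$ and take any $e\in N$. Every remaining site starts a ray in direction $e$ or $-e$ that avoids $\{0,e\}$, so all components are infinite. Lattice neighbours are joined by $G$-paths of bounded length, so all sites far from the origin lie in one component.

Let $d=1$. Take $e=\max N$ and $y\in N$ with $0<y<e$. Each nonzero residue class modulo $e$ is connected. The Cayley graph of $\mathbb Z/e\mathbb Z$ generated by $N$ is finite, connected and vertex-transitive, so it has no cut vertex. Hence all non-multiples of $e$ lie in one component. Each remaining site $ke$ is adjacent to $ke+y$. ∎

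Fix a finite connected set $H\subset G\setminus\{0,e\}$ that contains all other neighbours of $0$ and $e$. Choose $r$ so that $H\cup\{0,e\}$ and its translate by $-e$ lie in $Q_r$. Put
$$\Lambda^\circ=\{x:x+Q_{r+2R}\subset\Lambda\},\qquad w(x)=\exp(-\theta|x|_1),$$
$$\mu(A)=\sum_{x\in A}w(x),\qquad\epsilon_\Lambda=\mu(\mathbb Z^d\setminus\Lambda^\circ).$$
Let $\mathcal L$ be the generator of $(A_t)$ with $a=1$.

**Proposition 3.3.** There are $\theta,c,C>0$, independent of $\Lambda$, and a function $V$ on stable sets such that $c\mu\le V\le C\mu$ and
$$\mathcal LV(A)\le-cV(A)+C\epsilon_\Lambda\qquad\text{whenever }0\notin A.$$

*Proof.* Until $\theta$ is fixed, all constants are uniform in $\theta\in(0,1]$.

*Step 1: counting edges.* Define
$$\Phi(A)=\sum_{\{x,y\}\subset A}p(x-y)\frac{w(x)+w(y)}2,\qquad B(A)=\sum_{x\in A}w(x)f_{A^c}(x),\qquad P(A)=\sum_{x\text{ in a pair}}w(x).$$
Since $A$ has no isolated point, $\Phi$ is comparable to $\mu$.

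Adding or removing $x$ changes $\Phi$ by $\pm w(x)f_A(x)(1+O(\theta))$, and deleting isolated points does not change it. By the symmetry of $p$, transitions (i) contribute $B(1+O(\theta))$ to $\mathcal L\Phi$. In (ii) the factor $f_A(x)$ cancels, so these transitions contribute $-B(1+O(\theta))+O(\epsilon_\Lambda)$. Transitions (iii) contribute $-P$. Thus
$$\mathcal L\Phi\le C\theta B-P+C\epsilon_\Lambda.\tag{3.1}$$

*Step 2: spreading the gain over the boundary.* For $x\in\Lambda^\circ$, let $k_x(A)\in\{0,1,\dots,\infty\}$ be the least number of transitions (i) or (ii), of positive rate and at sites of $x+Q_r$, needed to make $x$ belong to a pair. It depends only on $A\cap(x+Q_{r+2R})$, and it is infinite if this set is empty.

If $x\in A$ has a neighbour $y\notin A$, then $k_x\le|H|+1$. To see this, choose $x'\in\{x+e,x-e\}\setminus\{y\}$ and add it to $A$ if necessary. The translate of $H$ that surrounds $\{x,x'\}$ is connected and contains $y$. Its sites can therefore be removed one after another by transitions (ii). This leaves $\{x,x'\}$ as a pair.

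All positive rates are at least some $c_0>0$. The transitions that can change $k_x$ have total rate at most some $C_0$. Put
$$\gamma=\min\Big\{\frac12,\frac{c_0}{C_0+1}\Big\},\qquad\psi_x=\gamma^{k_x}.$$
If $1\le k_x<\infty$, then $\mathcal L\psi_x\ge(c_0/\gamma-C_0)\psi_x\ge\psi_x$. Including the cases $k_x=0$ and $k_x=\infty$, we get
$$\mathcal L\psi_x\ge\psi_x-(C_0+1)\mathbf 1\{x\text{ is in a pair}\}.$$

Set $V=\Phi-\alpha\sum_{x\in\Lambda^\circ}w(x)\psi_x$. The sum is at most $C\mu(A)$, so $V$ is comparable to $\mu$ for a small fixed $\alpha\le1/(C_0+1)$. By (3.1) and the bound on $k_x$,
$$\mathcal LV\le C\theta B-\alpha\sum_{x\in\Lambda^\circ}w(x)\psi_x+C\epsilon_\Lambda\le(C\theta-c)B+C\epsilon_\Lambda.$$
Now fix $\theta$ so small that $C\theta\le c/2$.

*Step 3: isoperimetry.* It remains to show that $\mu(A)\le CB(A)$ when $0\notin A$. Let $\partial A$ be the set of sites of $A$ with a lattice neighbour outside $A$. Each such site is within bounded distance of a $G$-edge from $A$ to $A^c$, so $\mu(\partial A)\le CB$.

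For $x\in A$, an $\ell^1$-geodesic from 0 to $x$ contains some $z\in\partial A$, and $w(x)=w(z)w(x-z)$. Hence $\mu(A)\le\mu(\partial A)\mu(\mathbb Z^d)$. ∎

Exponential weights of this kind go back to Grannan and Swindle [GS].

### 3.3 Regeneration of boxes

Let $M=d(2d+1)+1$.

**Proposition 3.4.** For every $\eta>0$ there are $L\ge R$, $T$, $a<1$ and $n_0$ such that the following holds for $n\ge n_0$. Start with 2's on $Q_{2dL}$ and 1's elsewhere, and freeze the 1's outside $\Lambda=Q_{ML}$. With probability greater than $1-\eta$, no 1 enters $Q_L$ during $[0,T]$ and $Q_{(2d+1)L}$ is filled with 2's at time $T$.

*Proof.* Consider first $(A_t)$ with $a=1$. We have $V(A_0)\le Ce^{-2d\theta L}$ and $\epsilon_\Lambda\le Ce^{-\theta ML}$. Also $V(A)\ge ce^{-\theta d\ell}$ whenever $A$ meets $Q_\ell$.

Let $\tau$ be the first time that $A_t$ meets $Q_L$. Apply Dynkin's formula and Proposition 3.3 to $V(A_t)$ and to $e^{ct}V(A_t)$, both stopped at $\tau$. This gives
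$$\mathbb P(\tau\le T)\le Ce^{\theta dL}\big(e^{-2d\theta L}+Te^{-\theta ML}\big),$$
$$\mathbb P(\tau>T,\ A_T\cap Q_{(2d+1)L}\ne\emptyset)\le Ce^{\theta(M-1)L}\big(e^{-cT}+e^{-\theta ML}\big).$$
With $T=L^2$, both bounds tend to zero as $L\to\infty$. Fix $L$ so that their sum is below $\eta/3$.

The chain is finite and its rates are continuous in $a$. So the failure probability is below $2\eta/3$ for some $a<1$. Now apply Lemma 3.1. ∎

### 3.4 Extinction of type 1

As in Durrett [D2], we show that the blocks not controlled by type 2 do not percolate. A *$*$-path* in $\mathbb Z^{d+1}$ is a path with steps of sup-norm 1. In the setting of (F4), call a site $y$ *bad* if $\rho(y)<\infty$.

**Lemma 3.5.** If $q$ is close enough to 1, the probability that a $*$-path of bad sites joins a given site $y$ to sup-distance at least $m$ is at most $2^{-m/7}$.

*Proof.* Suppose such a path exists. By the Vitali covering lemma, it contains sites $y_i$ such that the balls of radii $r_i=\rho(y_i)$ around them are disjoint, and the balls of radii $3r_i$ cover the path. From these we extract a chain $y_1,\dots,y_j$ with
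$$|y_1-y|_\infty\le3r_1,\qquad|y_{i+1}-y_i|_\infty\le3r_i+3r_{i+1}+1\le7r_ir_{i+1},\qquad7\sum_ir_i\ge m.$$
Given the radii, there are at most $\prod_i(15r_i^2)^{d+1}$ choices of centres. The events $\{\rho(y_i)=r_i\}$ depend on disjoint balls, so they are independent. By (F4), the probability is at most
$$2^{-m/7}\sum_{j\ge1}\Big(\sum_{r\ge1}(15r^2)^{d+1}(2\eta)^r\Big)^j.$$
For small $\eta$ the inner sum is at most $1/2$. ∎

*Proof of Theorem 1.* Fix a supercritical $q<1$ for which Lemma 3.5 holds and each site is bad with probability less than $1/2$.

Call $(z,k)$, with $k\ge0$, *good* if the marks shifted by $(Lz,1+kT)$ produce the event of Proposition 3.4. These events have a dependence range that depends only on $d$. By (F2), we can choose the parameters in Proposition 3.4 so that the good sites contain an i.i.d. field of open sites of density $q$, independent of $\xi_1$. Extend this field to $k<0$.

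By Lemma 2.1 and ergodicity, almost surely there is $z_0$ such that $\xi_1\equiv2$ on $Lz_0+Q_{2dL}$ and $(z_0,0)$ starts an infinite open path. Call a site *wet* if an open path from $(z_0,0)$ reaches it. By monotonicity and induction, if $(z,k)$ is wet then $Lz+Q_{2dL}$ is filled with 2's at time $1+kT$, and there is no 1 in the block
$$\big(Lz+[0,L)^d\big)\times\big[1+kT,\,1+(k+1)T\big).$$

A site that is not bad is reached from level 0. So by (F3) there is $c\in(0,1)$ such that, almost surely for all large $k$, every $(z,k)$ with $|z|_\infty\le ck$ is wet or bad.

Suppose that the block of $(z,k)$ contains a 1, where $|z|_\infty\le ck/4$ and $k$ is large. Since $L\ge R$, the line of ancestors of this individual gives a $*$-path of non-wet sites from $(z,k)$ to level 0. This path consists of bad sites at least until it reaches distance $ck/4$ from $(z,k)$. By Lemma 3.5 and Borel–Cantelli, this happens for only finitely many $k$. This proves (W1).

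For fixed $z$ and large $k$, the site $(z,k)$ is wet with probability at least $1/2$. A 2 survives for time $T$ with probability $e^{-T}$. This proves (W2). ∎

## 4. The nearest-neighbour interface

From now on we are in the setting of Theorem 2, with $\lambda$ large. Write $\varepsilon=1/\lambda$ and $\lambda_i=\beta_i/\delta_i$.

In the Heaviside process, let $Y_t$ be the leftmost 2. We call $X_t<Y_t$ the *fronts* and put $D_t=Y_t-X_t-1$. For each type, the *gaps* $g_1,g_2,\ldots\ge1$ are the distances between its successive individuals, counted from its front. Let $M_m$ be the number of vacant sites between the $(m+1)$-th individuals of the two types.

### 4.1 Moment bounds

Without changing the law of the process, we may let a part of the arrows, of rate $3(\delta_1+\delta_2)$ on each directed edge, be shared by both types. The occupied set then contains the one-type contact process $\zeta$ built from the shared arrows and all the death marks. The process $\zeta$ satisfies (F1), and its rates do not depend on $\lambda$.

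**Lemma 4.1.** For all $m$ and $r$, $\ \sup_t\mathbb E(1+M_m(t))^r\le C_{m,r}\lambda$.

*Proof.* Let $Z_t\in[X_t,Y_t)$ be an integer marker that starts at 0 and moves by one step only when a birth at a front forces it to. It jumps at rate at most $C\lambda$.

Fix $t$ and an interval $I$. Let $\tau(x)$ be the extinction time of the dual of $\zeta$ started from $(x+I)\times\{t\}$, with the marks extended to negative times. If $Z_t+I$ is vacant at time $t$, then $\tau(Z_t)<\infty$.

For $j\ge1$ put $s=(t-j)^+$. The event $\{j-1<\tau(x)\le j\}$ is independent of $Z_s$, and by (F1) its probability is at most $Ce^{-2c(j+|I|)}$. Summing over the value $y$ of $Z_t-Z_s$ and using Cauchy–Schwarz,
$$\mathbb P(j-1<\tau(Z_t)\le j)\le Ce^{-c(j+|I|)}\sum_y\mathbb P(Z_t-Z_s=y)^{1/2}\le C\lambda j\,e^{-c(j+|I|)}.$$
So $Z_t+I$ is vacant with probability at most $C\lambda e^{-c|I|}$.

If $M_m\ge\ell$, there is a vacant interval of length at least $(\ell-2m-2)/(2m+3)$ within distance $\ell$ of $Z_t$. A union bound finishes the proof. ∎

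### 4.2 Isolation and regeneration

The next lemma is a two-type form of the classical edge coupling. It plays the role of the isolation segments of [MV].

**Lemma 4.2.** Let $\xi$ and $\xi'$ use the same marks, and suppose that no 2 lies between two 1's in $\xi_0$. Let $l_t$ be the leftmost 1 of $\xi_t$. Suppose that at time 0 the two processes agree on $[l_0,\infty)$ and $\xi'$ has no 2 to the left of $l_0$. Then the same holds at time $t$, with $l_t$, as long as $\xi_t$ contains a 1.

*Proof.* On a bounded time interval, the edges without arrows cut $\mathbb Z$ into finite pieces, so we may check one mark at a time. No 2 can appear between two 1's. Marks inside $[l_t,\infty)$ act identically on both processes. No 2 can pass the occupied site $l_t$, and arrows into $l_t$ have no effect.

If $l_t$ moves left by a birth, the same arrow leaves a 1 at the new site in $\xi'$. If $l_t$ moves right by a death, it passes only vacant sites. ∎

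The lemma also holds after reflection and after exchanging the types. Let $\zeta^{i,s}$ be the one-type process built from the $i$-marks, started fully occupied at time $s$. Lemma 4.2 shows that a Heaviside process started at any place at time $s$ has the following structure. Its 1's are $\zeta^{1,s}_t\cap(-\infty,X_t]$ and its 2's are $\zeta^{2,s}_t\cap[Y_t,\infty)$.

Its fronts therefore obey these rules, together with the mirror rules for $Y$:

* At a 1-arrow from $X$ to $X+1$, $X$ increases by one if $X+1<Y$.
* At a 1-death at $X$, $X$ moves to the nearest point of $\zeta^{1,s}$ on its left.

Consider two pairs of fronts in the same environment $(\zeta^1,\zeta^2)$. The rules preserve the order $X\le\tilde X$, $Y\le\tilde Y$. Indeed, if $X=\tilde X$ and $X$ advances, then $\tilde X+1<Y\le\tilde Y$, so $\tilde X$ advances too. Also $\tilde X$ cannot jump over $X$, because $X\in\zeta^1$. The argument for $Y$ is symmetric.

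For the rest of this subsection, constants may depend on $\lambda$. If $\nu$ is the number of births at the fronts during $[s,s+h]$, then $|X_t-X_s|\le2\nu+D_{s+h}$ on this interval. Since $\nu$ is dominated by a Poisson variable of mean $Ch$, Lemma 4.1 gives
$$\Big\|\sup_{s\le t\le s+h}|X_t-X_s|\Big\|_r\le C_r(1+h)\qquad(r\ge1).\tag{4.1}$$
The same bound holds for $Y$.

**Proposition 4.3 (regeneration).** Let $T\ge1$, $0\le s\le T^2$ and $\ell=\lceil\sqrt T\rceil$. Restart two Heaviside processes at time $s$, at positions $X_s\pm\ell$. Let $W^\pm$ be the displacements of their rightmost 1's during $[s,s+T]$. Each $W^\pm$ has the law of $X_T$ and is independent of the marks up to time $s$. Moreover,
$$\mathbb P\big(W^--\ell\le X_{s+T}-X_s\le W^++\ell\big)\ge1-CT^{-2}.$$

*Proof.* The first assertion is translation invariance. Put $h=T^{1/4}$ and consider three events.

1. All six fronts stay in $[-T^3,T^3]$ up to time $s+T$.
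2. $D_s<\ell/4$, and each front moves by less than $\ell/4$ during $[s,s+h]$.
3. For $i=1,2$, the processes $\zeta^{i,0}$ and $\zeta^{i,s}$ agree on $[-T^3,T^3]\times[s+h,s+T]$.

The first two fail with probability at most $CT^{-2}$, by (4.1) and Lemma 4.1 with $r$ large.

For the third, a discrepancy at a given space-time point requires a dual process to survive for time $h$ and then die. By (F1) this has probability at most $Ce^{-ch}$. A discrepancy persists for one time unit with probability bounded below. Integrating over time shows that the third event fails with probability at most $CT^4e^{-ch}$.

On the second event, the three pairs of fronts are ordered at time $s+h$. On the first and third, they then move in the same environment, so they remain ordered. ∎

**Corollary 4.4.** There is a constant $v$ such that $\mathbb EX_t/t\to v$ and $X_t/t\to v$ almost surely.

*Proof.* Let $m(t)=\mathbb EX_t$. Proposition 4.3 and (4.1) give
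$$|m(s+T)-m(s)-m(T)|\le C\sqrt T\qquad(s\le T^2).$$
Hence $|m(t)/t-m(T)/T|\le CT^{-1/2}$ for $t\in[T^{3/2},T^2]$. So the oscillation of $m(t)/t$ on $[t_0,t_0^{4/3}]$ is at most $Ct_0^{-1/3}$. Summing over successive such intervals shows that $m(t)/t$ converges to some $v$.

Now apply the proposition with $s=k^2$ and $T=2k+1$. By Borel–Cantelli, its bounds hold for all large $k$. Each of the sequences $(W_k^+)$ and $(W_k^-)$ is independent, with means $v(2k+1)+o(k)$ and variances $O(k^2)$. Kolmogorov's strong law gives $X_{k^2}/k^2\to v$, and (4.1) handles the intermediate times. ∎

**Corollary 4.5.** Type 1 wins if $v>0$, and type 2 wins if $v<0$.

*Proof.* Let $v>0$; the other case is symmetric. Start $\xi$ with 1's on $[-L,L]$ and 2's elsewhere. Let $X^+$ be the type 1 front of the Heaviside process with 1's on $(-\infty,L]$, and $X^-$ that of the reflected process with 1's on $[-L,\infty)$.

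By Lemma 4.2, the extreme 1's of $\xi_t$ are $X_t^-$ and $X_t^+$ as long as $\xi_t$ contains a 1. The event $\{X_t^-<0<X_t^+\ \forall t\}$ has probability tending to 1 as $L\to\infty$. On this event the 1's are never reduced to a single individual, so they survive. There is then no 2 in $[-vt/2,vt/2]$ for large $t$.

Lemma 2.1 and monotonicity now give (W1), with $c=v/3$. Then (W2) follows from the comparison with $\zeta$ and (F1). ∎

### 4.3 Stationary averages

By Lemma 4.1, the time-averaged laws of $D$ and the two gap sequences converge along a subsequence, together with all moments. Write $\langle\cdot\rangle$ for the limiting expectation, and let $\mathcal L$ now denote the generator of this process. Dynkin's formula gives $\langle\mathcal Lf\rangle=0$ for every polynomially bounded function $f$ of $D$ and finitely many gaps.

Let $g^{(i)}$ be the first gap of type $i$, and let $q_1=\langle\mathbf 1\{D\ge1\}\rangle$. Both fronts have speed $v$, so computing their drifts gives
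$$v/K=\lambda_1q_1-\langle g^{(1)}\rangle,\qquad-v=\lambda_2q_1-\langle g^{(2)}\rangle.\tag{4.2}$$

From here on, implied constants do not depend on $\lambda$.

**Lemma 4.6.** For all fixed $m,r,n\ge0$, $\ \langle(1+M_m)^r\mathbf 1\{M_m\ge n\}\rangle=O(\varepsilon^n)$.

*Proof.* Births never increase $M_m$. If $M_m\ge1$, some birth of rate at least $c\lambda$ decreases it. Only $2m+2$ deaths can change it, and after such a death it is at most $M_{m+1}+1$. For $n\ge1$, apply $\langle\mathcal Lf\rangle=0$ to $f=(1+M_m)^{r+1}\mathbf 1\{M_m\ge n\}$. This gives
$$\big\langle(1+M_m)^r\mathbf 1\{M_m\ge n\}\big\rangle\le C\varepsilon\big\langle(1+M_{m+1})^{r+1}\mathbf 1\{M_{m+1}\ge n-1\}\big\rangle.$$
Taking $n=1$ and using Lemma 4.1 shows that all moments of $M_m$ are $O(1)$. This is the case $n=0$ of the lemma, and induction on $n$ gives the rest. ∎

## 5. Computation of the speed

By (4.2), we need $\langle g^{(1)}\rangle-\langle g^{(2)}\rangle$ up to an error $O(\varepsilon^5)$.

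Fix one type, with death rate $\delta$ and first gap $g$. Primes refer to the other type, and $\sigma=\delta'/\delta$. Number the sites by their distance behind the front of the fixed type, the front itself being 0.

For a finite set $A$, let $\chi_A$ be the indicator that all sites of $A$ are vacant. Thus $\chi_\emptyset=1$, and $\chi_A=0$ if $0\in A$. We abbreviate $\{1,3\}$ to $13$, and so on. Put $H_k=\mathbf 1\{D\ge k\}$. For a set function $F$, define
$$\mathcal IF(A)=\lambda\sum_{x\in A,\ y\notin A,\ |x-y|=1}\big[F(A\cup y)-F(A)\big]+\sum_{x\in A}\big[F(A\setminus x)-F(A)\big].$$
If the fixed type has ratio $\lambda$, its contribution to $\mathcal L(\phi(D)\chi_A\chi'_B)$ is
$$\delta\chi'_B\Big\{\phi(D)\,\mathcal I\chi(A)+\phi(D+g)\chi_{A+g}-\phi(D)\chi_A+\lambda H_1\big[\phi(D-1)\chi_{A-1}-\phi(D)\chi_A\big]\Big\}.\tag{5.1}$$
The terms describe events behind the front, the death of the front individual, and a birth ahead of it.

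The monomial $H_k\chi_A\chi'_B$ has *degree* $n=k+|A|+|B|$. By Lemma 4.6, any term that forces $n$ vacant sites among $D$ and a bounded number of gaps has mean $O(\varepsilon^n)$. We use this throughout.

In particular, replacing $\lambda_2$ by $\lambda$ in $\langle\mathcal Lf\rangle=0$ causes an error $O(\varepsilon^{n+3})$ when $f$ is a monomial of degree $n\ge1$. We call the resulting identity the *balance equation* of $f$.

### Step 1. Leading order

Let $\partial(A)$ be twice the number of maximal intervals in $A$. Define $\kappa(\emptyset)=\omega_0=1$ and
$$\partial(A)\kappa(A)=\sum_{x\in A}\kappa(A\setminus x),\qquad\omega_k=\sum_{j=0}^{k-1}\omega_j\,\kappa(\{1,\dots,k-1-j\}).$$
By induction, $\kappa$ is translation invariant and multiplicative over maximal intervals. In particular,
$$\kappa(1)=\kappa(12)=\tfrac12,\quad\kappa(13)=\kappa(124)=\kappa(134)=\tfrac14,\quad\kappa(123)=\tfrac58,\quad\omega_1=1.$$

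**Lemma 5.1.** For a monomial of degree $n$,
$$\langle H_k\chi_A\chi'_B\rangle=\omega_k\kappa(A)\kappa(B)\,\varepsilon^n+O(\varepsilon^{n+1}).$$

*Proof.* We use induction on $n$. Call the monomial $f$, and put $\Theta=\omega_k\kappa(A)\kappa(B)\varepsilon^{n-1}$. We evaluate the mean of (5.1), divided by $\delta$, up to $O(\varepsilon^n)$.

Births contribute $-\lambda(\partial(A)+\mathbf 1_{k\ge1})\langle f\rangle$. Deaths in $A$ contribute $\partial(A)\Theta$. The death of the front contributes only through the cases $D=j$, $g=k-j$ with $0\le j<k$. By the definition of $\omega_k$, these sum to $\mathbf 1_{k\ge1}\Theta$.

So the fixed type contributes $\delta(\partial(A)+\mathbf 1_{k\ge1})(\Theta-\lambda\langle f\rangle)+O(\varepsilon^n)$. The other type contributes the same expression with $\delta'$ and $\partial(B)$. The balance equation gives $\lambda\langle f\rangle=\Theta+O(\varepsilon^n)$. ∎

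### Step 2. The basic equations

Put
$$z(A)=\langle\chi_A\rangle,\quad\pi(A)=\langle\chi_{A+g}\rangle,\quad q_k=\langle H_k\rangle,\quad u=\lambda q_1,\quad C_k(A)=\operatorname{Cov}(H_k,\chi_A).$$
Lemma 5.1 gives $u=1+O(\varepsilon)$ and
$$C_k(A)=O(\varepsilon^{k+|A|+1}).\tag{5.2}$$
The balance equations of $H_1$ and $\chi_A$ are
$$\lambda(q_1-q_2)=1-q_1+O(\varepsilon^4),\tag{5.3}$$
$$\mathcal Iz(A)+\pi(A)-z(A)+u\big[z(A-1)-z(A)\big]+\lambda\big[C_1(A-1)-C_1(A)\big]=O(\varepsilon^{|A|+3}).\tag{5.4}$$
Writing $F_k(A)=\langle H_k\chi_A\rangle$, the balance equation of $H_1\chi_A$ is
$$\mathcal IF_1(A)+\pi(A)+\sigma z(A)+\lambda F_2(A-1)+\sigma\lambda F_2(A)-(1+\sigma)(1+\lambda)F_1(A)=O(\varepsilon^4).$$
Subtract $q_1$ times (5.4) and use (5.3). The result is
$$\begin{aligned}\mathcal IC_1(A)&-(1+\sigma)(1+\lambda)C_1(A)+\lambda C_2(A-1)+\sigma\lambda C_2(A)\\&-u\big[C_1(A-1)-C_1(A)\big]+(1-q_1)S(A)=O(\varepsilon^4),\end{aligned}\tag{5.5}$$
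where
$$S(A)=\pi(A)+(u-1)z(A-1)-uz(A).$$

### Step 3. Second terms

We have $\pi(A)=z(A+1)+O(\varepsilon^{|A|+1})$. By Lemma 5.1 and (5.2), equation (5.4) reduces to
$$\mathcal Iz(A)=\mathbf 1\{1\in A\}\,z(A)+O(\varepsilon^{|A|+1}).\tag{5.6}$$
By induction on $|A|$, this determines $z(A)$ up to $O(\varepsilon^{|A|+2})$, with the same answer for both types. For example, for $A=13$ it reads
$$4\lambda z(13)=\lambda\big[2z(123)+z(134)\big]+z(1)+z(3)-3z(13)+O(\varepsilon^3).$$
With errors $O(\varepsilon^3)$ in the first line and $O(\varepsilon^4)$ in the second, we obtain
$$z(1)=\frac\varepsilon2-\frac{\varepsilon^2}4,\qquad z(x)=\frac\varepsilon2+\frac{\varepsilon^2}4\quad(x\ge2),$$
$$z(12)=\frac{\varepsilon^2}2-\frac{7\varepsilon^3}{16},\qquad z(23)=\frac{\varepsilon^2}2+\frac{3\varepsilon^3}8,\qquad z(13)=\frac{\varepsilon^2}4+\frac{3\varepsilon^3}{16}.$$
Put $J=\langle\chi_1\chi_{1+g}\rangle$. Splitting according to the value of $g$ gives
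$$\begin{aligned}
J&=z(13)-z(123)+z(124)+O(\varepsilon^4)=\tfrac14\varepsilon^2-\tfrac3{16}\varepsilon^3+O(\varepsilon^4),\\
\pi(1)&=z(2)-z(12)+J=\tfrac12\varepsilon+O(\varepsilon^3),\\
\pi(2)&=z(3)-z(13)+z(14)+O(\varepsilon^3)=\tfrac12\varepsilon+\tfrac14\varepsilon^2+O(\varepsilon^3),\\
\pi(12)&=z(23)-z(123)+z(134)+O(\varepsilon^4)=\tfrac12\varepsilon^2+O(\varepsilon^4).
\end{aligned}$$
Next, note that
$$\langle g\rangle=1+\sum_{m\ge1}z(\{1,\dots,m\}).\tag{5.7}$$
By (4.2), $u$ is a convex combination of $\langle g^{(1)}\rangle$ and $\langle g^{(2)}\rangle$, up to $O(\varepsilon^4)$. Together with (5.3), this gives
$$u=1+\tfrac12\varepsilon+\tfrac14\varepsilon^2+O(\varepsilon^3),\qquad\lambda q_2=\tfrac32\varepsilon+\tfrac34\varepsilon^2+O(\varepsilon^3).$$
These values show that $S(1)$ and $S(2)$ are $O(\varepsilon^3)$. For a singleton $x$, (5.2) and (5.5) give $(3+\sigma)\lambda C_1(x)=(1-q_1)S(x)+O(\varepsilon^3)$. Hence
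$$C_1(1),\ C_1(2)=O(\varepsilon^4).\tag{5.8}$$

### Step 4. The source terms

For $A=1$ and $A=2$, equation (5.4) reads
$$2\lambda z(1)=1+\lambda z(12)-(2+u)z(1)+\pi(1)-\lambda C_1(1)+O(\varepsilon^4),\tag{5.9}$$
$$2\lambda z(2)=1+\lambda z(12)+\lambda z(23)-(2+u)z(2)+\pi(2)+uz(1)+O(\varepsilon^3).$$
By Step 3, the right sides are known up to $O(\varepsilon^3)$. So $z(1)$ and $z(2)$ are the same for both types up to $O(\varepsilon^4)$, and hence so is $\pi(1)$.

Subtracting the two equations gives
$$2\lambda\big[z(2)-z(1)\big]=\varepsilon-\tfrac78\varepsilon^2+O(\varepsilon^3).$$
Thus $z(2)-z(1)=z(12)+O(\varepsilon^4)$, and so $\pi(1)-z(1)=J+O(\varepsilon^4)$. Also $(u-1)z(1)=\frac14\varepsilon^2+O(\varepsilon^4)$. Therefore
$$S(1)=-\tfrac3{16}\varepsilon^3+O(\varepsilon^4),\qquad S(12)=\pi(12)-uz(12)=\tfrac3{16}\varepsilon^3+O(\varepsilon^4).\tag{5.10}$$

### Step 5. The covariance $C_2(1)$

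We first show that
$$\operatorname{Cov}(\chi_1,\chi_1')=O(\varepsilon^4).\tag{5.11}$$
For the function $\chi_1$, the expression (5.1) equals $\delta(1-2\lambda\chi_1+\Psi)$, where
$$\Psi=\lambda\chi_{12}-2\chi_1+\chi_{1+g}-\lambda H_1\chi_1.$$
The balance equations of $\chi_1\chi_1'$, $\chi_1$ and $\chi_1'$ therefore combine to give
$$2\lambda(\delta+\delta')\operatorname{Cov}(\chi_1,\chi_1')=\delta\operatorname{Cov}(\Psi,\chi_1')+\delta'\operatorname{Cov}(\Psi',\chi_1)+O(\varepsilon^4).$$
The right side is $O(\varepsilon^3)$, because the leading terms factorise by Lemma 5.1. This proves (5.11).

Next, $\mathbf 1\{D+g\ge2\}=H_1+(1-H_1)\chi_1$. So for the function $H_2$, the expression (5.1) equals $\delta\Gamma$, where
$$\Gamma=H_1+(1-H_1)\chi_1-H_2+\lambda(H_3-H_2).$$
The balance equation of $H_2$ is $\langle\Gamma\rangle+\sigma\langle\Gamma'\rangle=O(\varepsilon^5)$. By Step 3,
$$\langle\Gamma-\Gamma'\rangle=\langle(1-H_1)(\chi_1-\chi_1')\rangle=O(\varepsilon^3).$$
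Hence $\langle\Gamma'\rangle=O(\varepsilon^3)$. Lemma 5.1, (5.8) and (5.11) now give
$$\langle\Gamma'\chi_1\rangle=\operatorname{Cov}(\Gamma',\chi_1)+O(\varepsilon^4)=-\lambda C_2(1)+O(\varepsilon^4).\tag{5.12}$$

The balance equation of $H_2\chi_1$ is
$$\mathcal IF_2(1)+\big\langle[H_1+(1-H_1)\chi_1]\chi_{1+g}\big\rangle-(1+\lambda)F_2(1)+\sigma\langle\Gamma'\chi_1\rangle=O(\varepsilon^4).$$
Up to terms that force three vacant sites, $\chi_{1+g}=\chi_2-\chi_{12}+\chi_{13}$ and $\chi_1\chi_{1+g}=\chi_{13}$. So by (5.2) and (5.8), the second term equals $q_1\pi(1)+(1-q_1)J+O(\varepsilon^4)$.

Subtract $q_2$ times (5.4) with $A=1$, and use (5.3) and (5.12). This gives
$$(3+\sigma)\lambda C_2(1)=(1-q_1)\big[\varepsilon\pi(1)+J-\lambda q_2z(1)\big]+O(\varepsilon^4).$$
By Step 3, $\varepsilon\pi(1)=\frac12\varepsilon^2+O(\varepsilon^4)$ and $\lambda q_2z(1)=\frac34\varepsilon^2+O(\varepsilon^4)$. Therefore
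$$C_2(1)=-\frac{3\varepsilon^4}{16(3+\sigma)}+O(\varepsilon^5).\tag{5.13}$$

### Step 6. Conclusion

By (5.2) and (5.8), equation (5.5) for $A=12$ and for $A=1$ becomes
$$(3+\sigma)\lambda C_1(12)=S(12)+O(\varepsilon^4),$$
$$(3+\sigma)\lambda C_1(1)=\lambda C_1(12)+\sigma\lambda C_2(1)+S(1)+O(\varepsilon^4).$$
Inserting (5.10) and (5.13) gives
$$C_1(12)=\frac{3\varepsilon^4}{16(3+\sigma)}+O(\varepsilon^5),\qquad C_1(1)=-\frac{3(1+\sigma)\varepsilon^4}{8(3+\sigma)^2}+O(\varepsilon^5).\tag{5.14}$$

Let $\Delta$ denote the value of a quantity for type 1 minus its value for type 2. Step 3 gives $\Delta z(A)=O(\varepsilon^{|A|+2})$ and $\Delta\pi(12)=O(\varepsilon^4)$. Step 4 shows that $\Delta z(1)$, $\Delta z(2)$ and $\Delta\pi(1)$ are $O(\varepsilon^4)$.

Equation (5.4) for $A=12$ is
$$2\lambda z(12)=\lambda z(123)+z(1)+z(2)-(3+u)z(12)+\pi(12)-\lambda C_1(12)+O(\varepsilon^5).$$
Applying $\Delta$ to this equation and to (5.9), we get
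$$2\Delta z(12)=-\Delta C_1(12)+O(\varepsilon^5),\qquad2\Delta z(1)=\Delta z(12)-\Delta C_1(1)+O(\varepsilon^5).$$
In (5.7), the terms with $m=3,4$ contribute $O(\varepsilon^5)$ to the difference. The terms with $m\ge5$ sum to $O(\varepsilon^5)$ by Lemma 4.6. So by (5.14),
$$\Delta\langle g\rangle=-\tfrac12\Delta C_1(1)-\tfrac34\Delta C_1(12)+O(\varepsilon^5)=\frac{3\varepsilon^4}{64}\,\Delta\!\left[\frac{\sigma-5}{(3+\sigma)^2}\right]+O(\varepsilon^5).$$
Here $\sigma=1/K$ for type 1 and $\sigma=K$ for type 2. Since
$$\frac{K-5}{(K+3)^2}-\frac{K(1-5K)}{(3K+1)^2}=\frac{(K^2-1)(5K^2+38K+5)}{(K+3)^2(3K+1)^2},$$
we obtain $\Delta\langle g\rangle=-b_*(K)\varepsilon^4+O(\varepsilon^5)$. Finally, (4.2) gives
$$\Big(1+\frac1K\Big)v=(\lambda_1-\lambda_2)q_1-\Delta\langle g\rangle=\big(b_*(K)-b\big)\varepsilon^4+O(\varepsilon^5).$$
Together with Corollaries 4.4 and 4.5, this proves Theorem 2. ∎
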